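\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\hE}{\hat E}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\title{Disorder chaos at the optimal scale in mixed $p$-spin models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take two copies of a mixed $p$-spin model on $N$ Ising spins, with a common external field and with couplings of correlation $t$. W.-K. Chen proved that, for even mixtures and fixed $t<1$, the overlap between the copies concentrates at a constant $u_t$. We show that a deviation from $u_t$ has probability at most $K\exp(-N(1-t)/K)$, with one constant $K$ for all $N$ and all $t\in[0,1]$. This holds for every mixture, odd interactions included, at every positive temperature, with or without a field. We also prove a lower bound of the same form whenever replica symmetry is broken. In that case chaos occurs if and only if $N(1-t)\to\infty$.
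\end{abstract}

\maketitle

\section{Introduction and main results}

A spin glass is chaotic in disorder if a small resampling of its couplings rearranges its Gibbs measure. This paper determines how small the resampling may be in the Sherrington--Kirkpatrick (SK) model and its mixed $p$-spin extensions. We first fix the model and recall the Parisi formula.

For $x,y\in\R^N$ put $(x,y)=N^{-1}\sum_i x_iy_i$ and $\|x\|^2=(x,x)$. Let $\xi(r)=\sum_{p\ge2}\beta_p^2r^p$ with $0<\sum_p2^p\beta_p^2<\infty$. For $\|x\|\le1$ define
\[
H(x)=\sum_{p\ge2}\frac{\beta_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p\le N}g_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},
\]
where $g=(g_{i_1\dots i_p})$ is a family of independent standard Gaussian variables. Thus $EH(x)H(y)=N\xi((x,y))$. Let $h_1,\dots,h_N$ be independent copies of a random variable $h$ with $E|h|<\infty$, independent of $g$. We allow $h=0$. The Gibbs measure $G$ on $\Sigma_N=\{-1,1\}^N$ is proportional to $\exp(H(\sigma)+\sum_ih_i\sigma_i)$.

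For a probability measure $\zeta$ on $[0,1]$ write $\zeta(r)=\zeta([0,r])$, and let $\Phi_\zeta$ solve
\[
\partial_r\Phi_\zeta=-\frac{\xi''(r)}2\Big(\partial_{xx}\Phi_\zeta+\zeta(r)(\partial_x\Phi_\zeta)^2\Big),\qquad \Phi_\zeta(1,x)=\log2\cosh x .
\]
The Parisi formula \cite{G03,Tal06,Pan14} states that
\begin{equation}\label{parisi}
\lim_{N\to\infty}\frac1NE\log\sum_{\sigma}e^{H(\sigma)+\sum_ih_i\sigma_i}=\cP:=\min_\zeta\Big(E\Phi_\zeta(0,h)-\frac12\int_0^1r\xi''(r)\zeta(r)\,dr\Big).
\end{equation}
Let $\mu$ be the minimizer, called the Parisi measure. We write $\Phi=\Phi_\mu$ and $c=\min\operatorname{supp}\mu$.

Now let $0\le t\le1$, and let $g^1,g^2$ be jointly Gaussian copies of $g$ whose corresponding entries form independent pairs of correlation $t$. They define Hamiltonians $H^1,H^2$ and, with the same fields $h_i$, Gibbs measures $G^1,G^2$. We study the overlap $R=(\sigma,\tau)$ under $G_{N,t}=G^1\otimes G^2$. To locate it, set
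\[
\psi_t(u)=E\,\partial_x\Phi(c,h+z_1)\,\partial_x\Phi(c,h+z_2),\qquad |u|\le c,
\]
where $(z_1,z_2)$ is a centered Gaussian pair, independent of $h$, with variances $\xi'(c)$ and covariance $t\xi'(u)$. The following is a slight extension of \cite[Proposition 1]{Chen13}.

\begin{proposition}\label{fixed}
For every $t\in[0,1]$ the map $\psi_t$ has exactly one fixed point $u_t$ in $[-c,c]$. It lies in $[0,c]$, it is continuous in $t$, and $u_1=c$. If $h=0$, then $u_t=0$.
\end{proposition}

Our main result bounds the deviations from $u_t$ for all correlations at once.

\begin{theorem}\label{main}
For every $\eps>0$ there is a constant $K$, depending only on $\eps$, $\xi$ and the law of $h$, such that for all $N\ge1$ and all $t\in[0,1]$,
\begin{equation}\label{upper}
EG_{N,t}\big(|R-u_t|\ge\eps\big)\le K\exp\Big(-\frac{N(1-t)}K\Big).
\end{equation}
\end{theorem}

Throughout the phase of broken replica symmetry, the exponent has the right order.

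\begin{theorem}\label{lower}
If $\mu$ is not a point mass, there are $\eps>0$ and $K$ such that for all $N\ge K$ and all $t\in[0,1]$,
\[
EG_{N,t}\big(|R-u_t|\ge\eps\big)\ge K^{-1}\exp\big(-KN(1-t)\big).
\]
\end{theorem}

\begin{corollary}\label{threshold}
Suppose that $\mu$ is not a point mass, and let $t=t_N$. Then $R-u_{t_N}\to0$ in probability under $EG_{N,t_N}$ if and only if $N(1-t_N)\to\infty$.
\end{corollary}

Chatterjee \cite{Cha09} gave the first proof of disorder chaos. It concerns even mixtures without a field, and applies when $(1-t)\log N\to\infty$. The result closest to ours is that of Chen \cite{Chen13}, who treated even mixtures with a field, found the equation for $u_t$, and proved the bound $K_t\exp(-N/K_t)$ for each fixed $0<t<1$. His method, the two-dimensional Guerra--Talagrand bound, was developed further in \cite{Chen14,Chen17}, where some odd interactions are admitted under a convexity assumption. Chen and Panchenko \cite{CP13} approached chaos through the Ghirlanda--Guerra identities. For ground states, see \cite{CHL18} for even mixtures and \cite{Eld20} for general mixtures without a field. Replica predictions for perturbations that vanish with $N$ can be found in \cite{Asp08}.

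More is known for the low temperature SK model without a field. By Chatterjee's variance formula, a bound $N^\alpha$ on the variance of the logarithm of the partition function gives chaos for $1-t\gg N^{\alpha-1}$. The recent preprints \cite{AL26b} and \cite{OAI26} obtain $\alpha=7/15$ and the exact value $\alpha=1/3$, respectively, so this route reaches $1-t\gg N^{-2/3}$ and no further. Aronow and Lopatto \cite{AL26a} have also identified the limiting overlap array at $t=1$ for even mixtures with a constant field. For those models their theorem would be a natural starting point for the qualitative Corollary \ref{threshold}, but it provides no rate. We do not use these three preprints. Theorem \ref{main} removes the parity and convexity assumptions and gives the optimal dependence on $N$ and $t$. Our constant $K$ comes from a compactness argument and is not explicit.

A comparison of the coupled free energy with $2\cP$ is not suited to the scale $1-t\approx1/N$, because the gain $N(1-t)$ can be smaller than the finite-size correction in \eqref{parisi}. We proceed differently. Suppose that an atypical overlap has probability $e^{-o(N(1-t))}$, and tilt the disorder in its favor. The tilt costs so little entropy that the second system, restricted to this overlap, still obeys Gaussian integration by parts. It follows that a suitable barycenter $m$ of the restricted system has Gaussian cavity fields. But $m$ also nearly maximizes the TAP free energy, so its cavity fields are given by the Parisi diffusion at time $\|m\|^2$. The two descriptions are compatible only if $\|m\|^2=c$, and near maximizers of this norm in the two systems have overlap $u_t$.

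Section \ref{method} deduces Theorem \ref{main} from two propositions. Section \ref{prelim} collects the results that we quote and three lemmas. The propositions are proved in Sections \ref{secpair} and \ref{seckey}, and Theorem \ref{lower} in Section \ref{seclower}. The letter $K$ denotes constants that do not depend on $N$ or $t$, and $|\cdot|$ is the unnormalized Euclidean or Frobenius norm.

\section{Methodology}\label{method}

We start by passing to sequences. Suppose that \eqref{upper} fails for some $\eps$. Then for each $k\ge3$ there are $N$ and $t$ for which its left side exceeds $ke^{-s/k}$, where $s=N(1-t)$. In particular $s>k\log k$. By the Dvoretzky--Kiefer--Wolfowitz inequality, the empirical distribution function of $(h_i)$ is within $k^{-1/2}$ of that of $h$, except with probability $2e^{-2N/k}\le2e^{-s/k}$. So for some realization of $(h_i)$ with this property, the conditional probability of $|R-u_t|\ge\eps$ is at least $e^{-s/k}$.

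Accordingly, until the end of Section \ref{seckey} we work along a sequence of values of $N$ such that
\begin{equation}\label{setting}
\begin{gathered}
t=t_N,\qquad s=N(1-t)\to\infty,\\
(h_i)_{i\le N}\text{ is deterministic and }N^{-1}\textstyle\sum_i\delta_{h_i}\text{ converges weakly to the law of }h.
\end{gathered}
\end{equation}
A sequence of events is \emph{negligible} if $\limsup s^{-1}\log P<0$, and \emph{exponentially unlikely} if $\limsup N^{-1}\log P<0$. The second property implies the first. We have to show that $\{|R-u_t|\ge\eps\}$ is negligible.

For $a\in[0,1]$ and $b\in[-1,1]$ let $\Lambda(a,b)=\inf_x(\Phi(a,x)-bx)$. For $m\in[-1,1]^N$ put
\begin{align*}
\Theta(m)&=\frac1N\sum_i\Lambda(\|m\|^2,m_i)-\frac12\int_{\|m\|^2}^1r\xi''(r)\mu(r)\,dr,\\
T(m)&=\frac{H(m)}N+\frac1N\sum_i(h_im_i-|h_i|)+\Theta(m).
\end{align*}
This is the generalized TAP free energy of Chen, Panchenko and Subag \cite{CPS}, with the order parameter fixed to be $\mu$. We have subtracted $|h_i|$ so that large fields cause no trouble, and we set $\cP_0=\cP-E|h|$ to match. Define
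\[
\cM_\delta(H)=\big\{m\in[-1,1]^N:\ \big|\|m\|^2-c\big|\le\delta,\ T(m)>\cP_0-\delta\big\}.
\]
The first ingredient compares these sets in the two systems.

\begin{proposition}\label{pair}
For every $\eps>0$ there is $\delta>0$ such that, outside an exponentially unlikely event, $|(m^1,m^2)-u_t|\le\eps$ for all $m^1\in\cM_\delta(H^1)$ and $m^2\in\cM_\delta(H^2)$. This does not require $s\to\infty$, and in particular holds for $t\equiv1$.
\end{proposition}

The second ingredient is the heart of the paper. Let $v$ be a random vector with values in a finite deterministic subset of $[-1,1]^N$. We say that $v$ is \emph{regular for $g^1$} if its conditional law given $(g^1,g^2)$ has the form $p(v\,|\,g^1)$, where $p$ is positive, smooth in $g^1$, and $|\nabla_{g^1}\log p|\le K\sqrt N$. A sample from $G^1$ is an example.

\begin{proposition}\label{key}
Let $v$ be regular for $g^1$, and given $(g^1,g^2,v)$ let $\tau$ have law $G^2$. For all $\eps,\delta>0$, outside a negligible event there is $m\in\cM_\delta(H^2)$ with $|(v,\tau-m)|\le\eps$.
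\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\delta\le\eps$ as in Proposition \ref{pair}, both for $t=t_N$ and for $t\equiv1$. Since $u_1=c$, the second case shows that $\cM_\delta(H^2)$ has diameter at most $2\sqrt\eps$. Here and in the rest of this proof we discard negligible events.

Let $\sigma$ and $\tau$ be sampled from $G^1$ and $G^2$. Proposition \ref{key} with $v=\sigma$ gives $m^2\in\cM_{\delta/4}(H^2)$ with $|(\sigma,\tau-m^2)|\le\eps$.

Next we replace $m^2$ by a vector that is regular for $g^2$. Cut the cube into closed cells of side at most $\eta$. In each cell that meets $\{|\|m\|^2-c|\le\delta\}$, select a point of the intersection that maximizes the deterministic function $T(m)-H(m)/N$. Call the resulting net $\mathcal N$. Write $T^2$ for the functional built from $H^2$. By \eqref{B} below, for small $\eta$ we have $\max_{\mathcal N}T^2\ge T^2(m^2)-\delta/4$. Take a constant $\beta$ with $|\mathcal N|e^{-\beta N\delta/4}\le e^{-N}$, and sample $v\in\mathcal N$ with probability proportional to $\exp\beta NT^2(v)$, conditionally independently of $\sigma$ and $\tau$. Then $v$ is regular for $g^2$, and $T^2(v)\ge\max_{\mathcal N}T^2-\delta/4$ except with probability $e^{-N}$. Hence $v\in\cM_\delta(H^2)$ and $\|v-m^2\|\le2\sqrt\eps$.

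Finally, Proposition \ref{key} with the two systems exchanged gives $m^1\in\cM_\delta(H^1)$ with $|(v,\sigma-m^1)|\le\eps$. Therefore
\[
|(\sigma,\tau)-u_t|\le|(\sigma,\tau-m^2)|+|(\sigma,m^2-v)|+|(\sigma-m^1,v)|+|(m^1,v)-u_t|\le3\eps+2\sqrt\eps .
\]
As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Preliminary results}\label{prelim}

We use four groups of known results. Like \eqref{parisi}, those in the first group are often stated for a constant or Gaussian field. For an integrable field one averages over $h$ in the same proofs.

\smallskip
\emph{The Parisi equation} \cite{AC15a,AC15b,Chen17}. We have $|\partial_x\Phi_\zeta|<1$ and $0<\partial_{xx}\Phi_\zeta\le1$. These derivatives are continuous in $(r,x)$, and $\partial_{xxx}\Phi_\zeta$ and $\Phi_\zeta(r,x)-|x|$ are bounded. The functions $\Phi_\zeta$ and $\partial_x\Phi_\zeta$ depend continuously on $\zeta$ in the uniform norm. Let $(Z_r)$ be a continuous centered Gaussian martingale with variance $\xi'(r)$, independent of $h$, and let
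\begin{equation}\label{sde}
X_r=h+Z_r+\int_0^r\xi''(q)\mu(q)M_q\,dq,\qquad M_r=\partial_x\Phi(r,X_r).
\end{equation}
Then $M$ is a martingale, and $\partial_x\Phi(r,x)=E(\tanh X_1\,|\,X_r=x)$. Since the drift is bounded, this formula gives
\begin{equation}\label{tail}
K^{-1}\min(1,e^{-2x})\le1-\partial_x\Phi(r,x)\le Ke^{-2x}.
\end{equation}
Minimality of $\mu$ implies (see \cite[Section 5]{Chen13} and \cite[Proposition 1]{Chen17})
\begin{equation}\label{optimal}
EM_c^2=c,\qquad \xi''(c)\,E\,\partial_{xx}\Phi(c,X_c)^2\le1 .
\end{equation}
Note that $X_r=h+Z_r$ for $r\le c$. The function $\Lambda$ is continuous on $[0,1]\times[-1,1]$ and Lipschitz in $a$, uniformly in $b$. By convex duality,
\begin{equation}\label{dual}
\Phi(a,x)=\max_{|b|\le1}\big(bx+\Lambda(a,b)\big),\quad\text{with the unique maximizer }b=\partial_x\Phi(a,x).
\end{equation}
On $(-1,1)$ we have $\partial_b\Lambda(a,b)=-x_a(b)$, where $x_a$ is the inverse function of $\partial_x\Phi(a,\cdot)$.

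\smallskip
\emph{Derivatives of the Hamiltonian} \cite[Appendix C]{BSZ}. Let $B$ be the supremum over $\|x\|\le1$ of $|H(x)|/N+\|\nabla H(x)\|+\|\nabla^2H(x)\|_{\rm op}$. There is $K_0$ such that
\begin{equation}\label{B}
P(B\ge K_0+x)\le e^{-N(1+x^2)/K_0},\qquad x\ge0.
\end{equation}

\smallskip
\emph{The TAP upper bound} \cite[Theorem 1]{CPS}. Let $\mathcal B_n(m,\rho)$ be the set of $(\tau^1,\dots,\tau^n)\in\Sigma_N^n$ such that all the numbers $(\tau^l,m)$ and $(\tau^l,\tau^{l'})$, $l\ne l'$, differ from $\|m\|^2$ by less than $\rho$. For every $\eta>0$ there are $n$ and $\rho>0$ such that, outside an exponentially unlikely event,
\begin{equation}\label{cps}
\frac1{nN}\log\sum_{\mathcal B_n(m,\rho)}\exp\sum_{l\le n}\big(H(\tau^l)-H(m)\big)\le\Theta(m)+\eta\quad\text{for all }m\in[-1,1]^N.
\end{equation}
In \cite{CPS} the right side is an infimum over order parameters, which we have bounded by its value at $\mu$. The idea of using many nearly orthogonal replicas is due to Subag \cite{Sub}.

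\smallskip
\emph{Positivity and synchronization.} Let $d\in\{1,2\}$. Let $S_N$ be finite sets of $d$-tuples $(m^1,\dots,m^d)$ of points of $[-1,1]^N$, whose Gram matrices converge uniformly to a fixed matrix. There are random functions $\pi_N$ on $S_N$ which, given some auxiliary parameters, are centered Gaussian with variance uniformly $o(N)$, and which have the following property.
\begin{itemize}
\item[(S)] Let $\nu_N$ be any probability measures on $S_N$, and let $m,\tilde m$ be two samples from the measure proportional to $e^{\pi_N}\nu_N$. Then the distance from the matrix $((m^j,\tilde m^k))_{j,k\le d}$ to the symmetric positive semidefinite matrices tends to $0$ in probability.
\end{itemize}
For $d=1$ this is Talagrand's positivity principle \cite[Section 3.3]{PanBook}. For $d=2$ it is part of Panchenko's synchronization theorem; see \cite[Theorem 3]{Pan18a} and \cite[Theorems 3 and 4]{Pan18b}. In both cases $\pi_N$ is the usual perturbation that enforces the Ghirlanda--Guerra identities, and the concentration that it requires is automatic for deterministic $\nu_N$. Since the sequence $\nu_N$ is arbitrary, (S) holds uniformly in $\nu_N$. It therefore applies to random $\nu_N$ independent of $\pi_N$. By Jensen's inequality, adding $\pi_N$ changes the expected logarithm of a partition function by $o(N)$.

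\smallskip
Our first lemma transfers \eqref{parisi} to the setting \eqref{setting}.

\begin{lemma}\label{free}
Let $F_N=N^{-1}\log\sum_\sigma\exp(H(\sigma)+\sum_i(h_i\sigma_i-|h_i|))$. For every $\delta>0$ the event $|F_N-\cP_0|>\delta$ is exponentially unlikely.
\end{lemma}

\begin{proof}
Suppose that two field vectors differ by at most $\eta\le1$ at all sites outside a set of at most $\eta N$ sites. Replacing the spins of this set by $1$ inside $H$ changes $H$ by at most $2BN\sqrt\eta$. Summing over each of these spins then gives a factor $1+e^{-2|h_i|}\in[1,2]$. So the two values of $EF_N$ differ by at most $K\sqrt\eta$. Also, $EF_N$ is bounded and symmetric in the fields. After sorting, our fields are close in the above sense to an i.i.d.\ sample, with probability tending to one. Hence $EF_N\to\cP_0$ by \eqref{parisi}, and Gaussian concentration finishes the proof.
\end{proof}

The second lemma detects the point $c$. Large exponential moments of a cavity field are also used to separate overlap levels in \cite{AL26a}.

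\begin{lemma}\label{nongauss}
Fix the value of $h$ in \eqref{sde}, and let $c<a\le1$. If $\kappa$ is a bounded random variable independent of $Z$, then $Y=X_a-h-\kappa M_a$ does not have the law $N(0,\xi'(a))$.
\end{lemma}

\begin{proof}
Put $\kappa_0=\int_0^a\xi''\mu$ and $A=\int_0^a\xi''(r)\mu(r)(1-M_r)\,dr\ge0$. Then
\[
Y=Z_a+D,\qquad D=\kappa_0-\kappa-A+\kappa(1-M_a).
\]
Let $P_\lambda$ have density $\exp(\lambda Z_a-\lambda^2\xi'(a)/2)$. Under $P_\lambda$ the process $(Z_r-\lambda\xi'(r))_{r\le a}$ has the original law of $Z$, and the law of $\kappa$ is unchanged. If $Y$ had the stated law, then $E_\lambda e^{\lambda D}=1$ for all $\lambda$.

Let $\lambda\to\infty$. Since $X-Z$ is bounded, \eqref{tail} gives $M_r\to1$ in $P_\lambda$-probability for $0<r\le a$. Thus $D-(\kappa_0-\kappa)\to0$ in probability. If $P(\kappa<\kappa_0)>0$, it follows that $E_\lambda e^{\lambda D}\to\infty$. So we may assume that $\kappa\ge\kappa_0$, and then
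\[
e^{\lambda D}\le e^{-\lambda A}+\big(e^{K\lambda(1-M_a)}-1\big).
\]
Choose $c<b<b'<a$, so that $\int_0^b\xi''\mu>0$. The event $\sup_{r\le a}|Z_r-\lambda\xi'(r)|\le1$ has a positive $P_\lambda$-probability that does not depend on $\lambda$. On this event $A\ge K^{-1}e^{-2\lambda\xi'(b)}$ by \eqref{tail}. On the other hand, $Z_a\ge\lambda\xi'(b')$ except with probability $e^{-\lambda^2/K}$, and then $1-M_a\le Ke^{-2\lambda\xi'(b')}$. For large $\lambda$ we obtain
\[
E_\lambda e^{\lambda D}\le1-K^{-1}e^{-2\lambda\xi'(b)}+K\lambda e^{-2\lambda\xi'(b')}+e^{K\lambda-\lambda^2/K}<1.\qedhere
\]
\end{proof}

The third lemma prepares an arbitrary measure, at a cost in entropy that does not grow with $N$. It combines the argument of Ghirlanda and Guerra \cite{GG} with a martingale argument in the spirit of \cite{EldTame}. For a probability measure $G_0$ on $\Sigma_N$ and $y\in\R^N$, let $G_0^y$ be the probability measure proportional to $G_0(\tau)\exp(y\cdot\tau/\sqrt N)$. We write $\KL$ for relative entropy and $R_{ll'}=(\tau^l,\tau^{l'})$.

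\begin{lemma}\label{pert}
For each $n\ge1$ there is a constant $L_n$, and for each $N$ a random pair $(y,\omega)$ with $y\in\R^N$, such that the following holds for every $G_0$. Given $(y,\omega)$, let $\tau^1,\tau^2,\dots$ be independent samples from $G_0^y$. Let $\hE$ denote conditional expectation given $\omega$, and let $N\Gamma$ be the covariance matrix of $\tau^1$ under $\hE$. Then
\begin{gather}
E\,\KL(G_0^y\,|\,G_0)\le L_n,\qquad E|\Gamma|^2\le12/n,\label{pert1}\\
E\sup_Q\big|2\hE QR_{13}-\hE QR_{12}-\hE Q\,\hE R_{12}\big|\le K/\sqrt n,\label{pert2}
\end{gather}
where the supremum is over all functions $Q=Q(\tau^1,\tau^2)$ with $|Q|\le1$, and $K$ is universal.
\end{lemma}

\begin{proof}
Put $b_1=n$ and $b_{j+1}=n(1+9b_j^2)$. For $j\le n+1$ let $\lambda_j$ be uniform on $[b_j,2b_j]$ and let $\gamma_j$ be standard Gaussian in $\R^N$, all independent. Set $y=\sum_j\lambda_j\gamma_j$. Let $\cF_k$ be generated by all the $\lambda_j$ and by the $\gamma_j$ with $j>k$. Given $\cF_k$, the vector $y$ is Gaussian with covariance $\rho_k^2I$, where $b_k\le\rho_k\le3b_k$. We let $\omega$ consist of an independent uniform index $k\in\{1,\dots,n\}$ and of the variables that generate $\cF_k$.

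Write $x=\tau/\sqrt N$ and $\ell(y)=\log\sum_\tau G_0(\tau)e^{y\cdot x}$. Then $|\nabla\ell|\le1$, and $\nabla^2\ell$ is positive semidefinite with trace at most one. Since $E\ell(y)\ge0$, integration by parts gives
\[
E\,\KL(G_0^y\,|\,G_0)=E\big(y\cdot\nabla\ell(y)-\ell(y)\big)\le9b_{n+1}^2=:L_n .
\]

Let $\Gamma_k$ be the covariance matrix of $x$ given $\cF_k$, and let $A_k=E(\nabla^2\ell(y)\,|\,\cF_k)$. Integration by parts gives $A_k\preceq\rho_k^{-1}I$. The Gaussian Poincar\'e inequality and $(\nabla^2\ell)^2\preceq\nabla^2\ell$ give
\[
\Gamma_k=A_k+\operatorname{Cov}(\nabla\ell(y)\,|\,\cF_k)\preceq(1+9b_k^2)A_k .
\]
Hence $E(\Gamma_k\,|\,\cF_{k+1})\preceq(1+9b_k^2)A_{k+1}\preceq I/n$, and so $E\tr(\Gamma_k\Gamma_{k+1})\le1/n$. The sequences $E(xx^T|\cF_k)$ and $E(x|\cF_k)$ are reverse martingales of norm at most one. Orthogonality of their increments yields $\sum_{k\le n}E|\Gamma_k-\Gamma_{k+1}|^2\le2+8$. Since $|\Gamma_k|^2\le|\Gamma_k-\Gamma_{k+1}|^2+2\tr(\Gamma_k\Gamma_{k+1})$, we get $\sum_{k\le n}E|\Gamma_k|^2\le12$. This proves \eqref{pert1}.

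Now fix all of $\omega$ except $\lambda=\lambda_k$, and put $b=b_k$. Regard $\ell(y)$ as a convex function $f(\lambda)$ on $[0,3b]$, and let $\bar f=\hE f$. Then $\hE|f-\bar f|\le4b$ by the Poincar\'e inequality, and $\bar f'(\lambda)=\lambda(1-\hE R_{12})\in[0,\lambda]$. The mean and variance of $\gamma_k\cdot x$ under $G_0^y$ are $f'$ and $f''$. Comparing $f'$ with its difference quotients of step $\sqrt b$, we find for $\lambda\in[b,2b]$ that
\[
d(\lambda):=\hE\big|\gamma_k\cdot x-\bar f'(\lambda)\big|\le\bar f''(\lambda)^{1/2}+12\sqrt b+\bar f'(\lambda+\sqrt b)-\bar f'(\lambda-\sqrt b).
\]
The average of the right side over $[b,2b]$ is at most $K\sqrt b$. Finally, integration by parts gives $\hE\,Q\,\gamma_k\cdot x^1=\lambda\hE Q(1+R_{12}-2R_{13})$. So the supremum in \eqref{pert2} is at most $d(\lambda)/b$, and $b\ge n$.
\end{proof}

\section{Proofs of Propositions \ref{fixed} and \ref{pair}}\label{secpair}

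\begin{proof}[Proof of Proposition \ref{fixed}]
By \eqref{optimal} and the Cauchy--Schwarz inequality, $\psi_t$ maps $[-c,c]$ into itself, so it has a fixed point. For $|u|<c$,
\[
\psi_t'(u)=t\xi''(u)\,E\,\partial_{xx}\Phi(c,h+z_1)\,\partial_{xx}\Phi(c,h+z_2).
\]
Here $|\xi''(u)|\le\xi''(c)$, the pair $(z_1,z_2)$ is nondegenerate, and $\partial_{xx}\Phi(c,\cdot)$ is not constant. The Cauchy--Schwarz inequality is therefore strict, and \eqref{optimal} gives $\psi_t'(u)<1$. So the fixed point is unique, and hence continuous in $t$. It is nonnegative because $\psi_t(0)=EM_0^2\ge0$. If $h=0$, then $M_0=0$ by symmetry and $u_t=0$. Lastly, $\psi_1(c)=c$ by \eqref{optimal}.
\end{proof}

Before turning to pairs, we describe the near maximizers of $T$ in one system. This will be needed in Section \ref{seckey}, and its proof is the model for that of Proposition \ref{pair}. Related descriptions appear in \cite{CPS,AL26a}.

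\begin{lemma}\label{single}
{\rm(a)} For every $\delta>0$ the event $\max T>\cP_0+\delta$ is exponentially unlikely.

{\rm(b)} Let $\varphi$ be bounded and continuous on $\R\times[-1,1]$, and let $\eps>0$. There is $\delta>0$ such that, outside an exponentially unlikely event, every $m$ with $T(m)>\cP_0-\delta$ satisfies
\begin{equation}\label{emp}
\Big|\frac1N\sum_i\varphi(h_i,m_i)-E\varphi(h,M_{\|m\|^2})\Big|<\eps .
\end{equation}
\end{lemma}

\begin{proof}
Let $S_N$ be deterministic closed subsets of the cube on which $\|m\|^2\to a$ uniformly. We claim that, as $\lambda\to0$,
\begin{equation}\label{guerra}
\limsup_NE\max_{S_N}\Big(T(m)+\frac\lambda N\sum_i\varphi(h_i,m_i)\Big)\le\cP_0+\lambda E\varphi(h,M_a)+o(\lambda).
\end{equation}
In $T$ we may replace $\|m\|^2$ by $a$. Put $U_i(b)=h_ib-|h_i|+\Lambda(a,b)+\lambda\varphi(h_i,b)$. As in Section \ref{method}, at a cost $K\eta$ we may replace $S_N$ by a subset $\mathcal N$ of at most $(3/\eta)^N$ points, where $\eta\le1$.

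We use Guerra's interpolation \cite{G03} in the form of \cite[Section 3.4]{PanBook}. Let $\zeta$ be finitely supported, with values $0<\zeta_0<\dots<\zeta_{k-1}<1$ on the intervals $[q_l,q_{l+1})$, where $0=q_0<\dots<q_k=a$. For $\beta\ge1$ let $(w_\alpha)$ be the Ruelle cascade with parameters $\zeta_l/\beta$. Take independent centered Gaussian processes $z_{\alpha,i}$, $i\le N$, and $y_\alpha$, with covariances $\xi'(q)$ and $q\xi'(q)-\xi(q)$ at $q=q_{\alpha\wedge\alpha'}$. For $0\le\rho\le1$ consider
\[
\frac1{\beta N}E\log\sum_{\alpha,\,m\in\mathcal N}w_\alpha e^{\pi_N(m)}\exp\beta\Big(\sqrt\rho\,\big(H(m)+\sqrt Ny_\alpha\big)+\sum_i\big(\sqrt{1-\rho}\,z_{\alpha,i}m_i+U_i(m_i)\big)\Big).
\]
Its derivative in $\rho$ is $-\frac\beta2E\langle\Delta((m,\tilde m),q_{\alpha\wedge\tilde\alpha})\rangle+o(1)$, where $\langle\cdot\rangle$ averages over two replicas and
\[
\Delta(x,q)=\xi(x)-\xi(q)-\xi'(q)(x-q).
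\]
Since $\Delta\ge0$ on $[0,1]^2$, property (S) shows that the derivative is at most $o(1)$. We compare $\rho=1$ with $\rho=0$, where we bound the sum over $m$ by $|\mathcal N|$ times the maximum over the cube. The standard evaluation of cascade averages gives
\begin{equation}\label{endpoint}
\frac1NE\max_{\mathcal N}\Big(H(m)+\sum_iU_i(m_i)\Big)\le\frac1N\sum_i\big(f_{i,0}(h_i)-|h_i|\big)-\frac12\int_0^ar\xi''\zeta\,dr+\frac{\log(3/\eta)}\beta+o(1).
\end{equation}
Here $f_{i,l}(x)=\zeta_l^{-1}\log E\exp\zeta_lf_{i,l+1}(x+Z_{q_{l+1}}-Z_{q_l})$, and
\[
f_{i,k}(x)=\max_{|b|\le1}\big(bx+\Lambda(a,b)+\lambda\varphi(h_i,b)\big)=:\Phi(a,x)+d_\lambda(h_i,x).
\]
By \eqref{dual}, the continuous function $d_\lambda$ satisfies $|d_\lambda|\le K|\lambda|$, and $d_\lambda(h,x)/\lambda\to\varphi(h,\partial_x\Phi(a,x))$ as $\lambda\to0$.

Let $X^\zeta$ be the diffusion \eqref{sde} for $\zeta$. Its transition from $x$ at time $q_l$ to $x'$ at time $q_{l+1}$ has density $\exp\zeta_l(\Phi_\zeta(q_{l+1},x')-\Phi_\zeta(q_l,x))$ with respect to the Gaussian transition. Since $\zeta_l\le1$, Jensen's inequality and decreasing induction on $l$ give
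\[
f_{i,0}(h_i)\le\Phi_\zeta(0,h_i)+\sup|\Phi-\Phi_\zeta|+\log E\big(e^{d_\lambda(h_i,X^\zeta_a)}\,\big|\,X_0^\zeta=h_i\big).
\]
Insert this in \eqref{endpoint}, and let $N\to\infty$, $\beta\to\infty$, $\eta\to0$ and $\zeta\to\mu$, in this order. The left side of \eqref{guerra} is then at most $\cP_0+Ed_\lambda(h,X_a)+K\lambda^2$. The claim follows by dominated convergence.

The maximum of $T$ over a deterministic set is a $\sqrt{\xi(1)/N}$-Lipschitz function of $g$. By Gaussian concentration it is enough to show that $\limsup E\max_{A_N}T\le\cP_0$ when $A_N$ is the cube, and that the inequality is strict when $A_N$ is the set where \eqref{emp} fails. Cut $A_N$ according to the interval $[j/N,(j+1)/N]$ that contains $\|m\|^2$ and, in the second case, according to the sign of the deviation in \eqref{emp}. By concentration again, $E\max_{A_N}T$ exceeds the expected maximum over the best piece by $o(1)$. Pass to a subsequence that realizes the upper limit, and on which the best pieces have a fixed sign and satisfy $\|m\|^2\to a$. Then \eqref{guerra} with $\lambda=0$ proves (a). In the second case, a small $\lambda$ of the same sign as the deviation gives the bound $\cP_0-|\lambda|\eps+o(\lambda)<\cP_0$.
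\end{proof}

\begin{proof}[Proof of Proposition \ref{pair}]
Suppose that no $\delta$ works. We use concentration and a diagonal argument in $\delta$, and we cut according to the value of $(m^1,m^2)$ as in the preceding proof. Along a subsequence this produces deterministic sets $S_N$ of pairs with
\begin{equation}\label{tight}
\liminf_NE\max_{S_N}\big(T^1(m^1)+T^2(m^2)\big)\ge2\cP_0,
\end{equation}
where $T^j$ is built from $H^j$. Moreover $t\to t_0$, the Gram matrices on $S_N$ converge uniformly to
$Q=\left(\begin{smallmatrix}c&u\\u&c\end{smallmatrix}\right)$, and $|u|\le c$, $|u-u_{t_0}|\ge\eps$.

Add $\lambda((m^1,m^2)-u)$ to the function in \eqref{tight}, which changes it by $o(1)$. As before, pass to a net, introduce an inverse temperature $\beta$, and add $\pi_N$. No cascade is needed this time. We interpolate between $H^1(m^1)+H^2(m^2)$ and $\sum_i(z_{1,i}m_i^1+z_{2,i}m_i^2)$, where the $(z_{1,i},z_{2,i})$ are independent copies of the pair in the definition of $\psi_t(u)$. Put $t_{11}=t_{22}=1$, $t_{12}=t_{21}=t$ and $O_{jk}=(m^j,\tilde m^k)$. The derivative along the interpolation is
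\[
-\frac\beta2E\Big\langle\sum_{j,k}t_{jk}\Delta(O_{jk},Q_{jk})\Big\rangle+o(1).
\]
Although $\xi$ need not be convex, this is at most $o(1)$. Indeed, by (S) we may assume in the limit that $O$ is symmetric and positive semidefinite. Then $D=Q-O$ is half the Gram matrix of the vectors $m^j-\tilde m^j$, so it is also positive semidefinite. Taylor's formula gives
\[
\sum_{j,k}t_{jk}\Delta(O_{jk},Q_{jk})=\int_0^1(1-r)\sum_{j,k}t_{jk}D_{jk}^2\,\xi''\big((1-r)Q_{jk}+rO_{jk}\big)\,dr .
\]
By the Schur product theorem, the inner sum adds up the entries of a positive semidefinite matrix. Hence it is nonnegative.

At the linear end of the interpolation we maximize over each site separately. Letting $N\to\infty$, $\beta\to\infty$ and $\eta\to0$, we bound the left side of \eqref{tight} by
\[
E\max_{|b_1|,|b_2|\le1}\Big(\sum_{j=1,2}\big(b_j(h+z_j)+\Lambda(c,b_j)-|h|\big)+\lambda b_1b_2\Big)-\lambda u-\int_c^1r\xi''\mu\,dr,
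\]
where now $Ez_1z_2=t_0\xi'(u)$. Since $\mu$ vanishes on $[0,c)$, we have $E\Phi(c,h+z_j)=E\Phi(0,h)$. By \eqref{dual}, the last display therefore equals $2\cP_0+\lambda(\psi_{t_0}(u)-u)+o(\lambda)$. Proposition \ref{fixed} gives $\psi_{t_0}(u)\ne u$, so a suitable small $\lambda$ contradicts \eqref{tight}.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{seckey}

In this section we write $g,H,G$ for $g^2,H^2,G^2$, and
\[
g^1=tg+\sqrt{1-t^2}\,g',
\]
where $g'$ is an independent copy of $g$. Cover $[-1,1]$ by finitely many intervals $I$ of length $\eps$. For each of them define
\begin{align*}
A_v&=\{\tau\in\Sigma_N:(v,\tau)\in I\},\\
\Psi&=\sup\big\{T(m):\ \big|\|m\|^2-c\big|\le\delta,\ (v,m)\in I\big\},\\
W&=G(A_v)\exp\big(-N(\Psi-\cP_0+\delta)_+\big),
\end{align*}
with $\sup\emptyset=-\infty$. The probability of the exceptional event in Proposition \ref{key} is at most $\sum_IEW$. Note that $W\le1$. If $A_v\neq\emptyset$, then $\log W$ is a $K\sqrt N$-Lipschitz function of $g$.

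Suppose that the proposition fails. Then for some $I$, along a subsequence, $EW\ge e^{-\theta^2s}$ with $\theta=\theta_N\in(0,1)$ tending to $0$. Let $\nu$ be the law of $(g,g',v)$ tilted by $W^\theta/EW^\theta$. Since $W^\theta\ge W$ and $\KL(\nu\,|\,P)\ge0$,
\begin{equation}\label{tilt}
\frac{d\nu}{dP}\le e^{\theta^2s},\qquad E_\nu\big(-\log G(A_v)\big)+NE_\nu(\Psi-\cP_0+\delta)_+=E_\nu(-\log W)\le\theta s .
\end{equation}
In particular, exponentially unlikely events have $\nu$-probability tending to $0$, and $E_\nu B^2\le K$ by \eqref{B}.

Apply Lemma \ref{pert} to $G_0=G(\,\cdot\,|A_v)$. We take $(y,\omega)$ independent of $(g,g',v)$, and let $n\to\infty$ so slowly that $L_n=o(s)$. From now on $\nu$ includes this extra randomness, and $\hE$ is the conditional expectation given $(g,g',v,\omega)$. By \eqref{pert1} and \eqref{tilt},
\begin{equation}\label{entropy}
E_\nu\KL(G_0^y\,|\,G)\le L_n+\theta s=o(s).
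\end{equation}
Define
\begin{gather*}
m=\hE\tau^1,\qquad a=\|m\|^2,\qquad C_{ij}=\hE\,\tau_i^1(\tau_j^1-\tau_j^2),\qquad \chi=1-\hE R_{12},\\
\kappa_N=\xi''(a)\chi,\qquad Y_i=\partial_iH(m)-\kappa_Nm_i .
\end{gather*}
These are functions of $(g,v,\omega)$, smooth in $g$. The $Y_i$ play the role of cavity fields. The matrix $C$ is the averaged covariance of $G_0^y$, so $0\preceq C\preceq N\Gamma$. Hence
\begin{equation}\label{small}
|C|\le N|\Gamma|,\qquad \hE(x,\tau^1-m)^2\le|\Gamma|\,\|x\|^2\ \text{ for all }x,\qquad |\Gamma|\le1,\qquad E_\nu|\Gamma|^2\to0 .
\end{equation}
Since $I$ is an interval, $(v,m)\in I$. We will prove that
\begin{equation}\label{goal}
T(m)\to\cP_0\quad\text{and}\quad a\to c\qquad\text{in $\nu$-probability},
\end{equation}
along a further subsequence. This gives $\nu(\Psi>\cP_0-\delta/2)\to1$, which contradicts \eqref{tilt} because $\theta s/N\to0$. The first half of \eqref{goal} is the easier one.

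\begin{lemma}\label{near}
In $\nu$-probability, $T(m)\to\cP_0$ and $\max T\to\cP_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{single}(a), we only need a lower bound on $T(m)$. Let $\hat G$ be the law of $\tau^1$ under $\hE$, and let $\Ent$ denote Shannon entropy. Then
\begin{equation}\label{gibbs}
F_N-\frac1N\KL(\hat G\,|\,G)=\frac1N\Big(\hE H(\tau^1)+\Ent\hat G+\sum_i(h_im_i-|h_i|)\Big).
\end{equation}
The left side tends to $\cP_0$, by Lemma \ref{free}, \eqref{entropy} and the convexity of $\KL$.

Fix $\eta>0$, and take $k$ replicas and $\rho>0$ for which \eqref{cps} holds. Two independent samples $\tau,\tilde\tau$ from $\hat G$ satisfy $E(\tau-m,\tilde\tau-m)^2=|\Gamma|^2$. Together with \eqref{small}, this shows that $p=\hat G^{\otimes k}(\mathcal B_k(m,\rho)^c)$ tends to $0$ in probability. Split $\hat G^{\otimes k}$ into its parts on $\mathcal B_k(m,\rho)$ and on the complement, and apply the Gibbs variational inequality to each part. With $\nu$-probability tending to one, this gives
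\[
\frac1N\big(\hE H(\tau^1)-H(m)+\Ent\hat G\big)\le(1-p)\big(\Theta(m)+\eta\big)+p\,(2B+\log2)+\frac{\log2}{kN}.
\]
Since $\Theta$ is bounded, the right side of \eqref{gibbs} is at most $T(m)+\eta+o(1)$ in probability.
\end{proof}

For the second half of \eqref{goal} we integrate by parts under $\nu$. Write $H(x)=g\cdot e(x)$, where $e(x)\in\ell^2$ and $e(x)\cdot e(x')=N\xi((x,x'))$. For a vector field $V$ with values in $\ell^2$, let $\dv V$ be its divergence in $g$. If infinitely many $\beta_p$ are nonzero, each integration by parts below is first applied to the coordinates of degree at most $p$. We then let $p\to\infty$ at fixed $N$, which the decay of $\beta_p$ permits. Let
\[
S=\nabla_{g^1}\log p(v\,|\,g^1),\qquad\text{so that }|S|\le K\sqrt N .
\]
Given $(g',v,\omega)$, the density of $g$ with respect to the Gaussian law is proportional to $p(v\,|\,g^1)W^\theta$. So for the smooth fields $V=V(g,v,\omega)$ used below, which satisfy $|V|\le K/\sqrt N$,
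\begin{equation}\label{ibp}
E_\nu(V\cdot g-\dv V)=t\,E_\nu V\cdot S+O(\theta).
\end{equation}
A priori $V\cdot S$ is of order one. The next lemma shows that its mean vanishes when $V$ sees $v$ only through finitely many replicas. This is where the scale $N(1-t)$ enters.

\begin{lemma}\label{score}
Fix $k\ge1$. Given $(g,g',v,\omega)$, let $\boldsymbol\tau$ consist of $k$ independent pairs, each with the law of $(\tau^1,\tau^2)$ under $\hE$. If $V=V(g,\boldsymbol\tau)$ and $|V|\le K/\sqrt N$, then $E_\nu V\cdot S\to0$.
\end{lemma}

\begin{proof}
Let $P'$ be the law under which $g$ and $g'$ are independent standard Gaussian families and $\boldsymbol\tau$ consists of $2k$ independent samples from $G$. By the chain rule, convexity, \eqref{tilt} and \eqref{entropy}, the relative entropy $\mathcal K$ of the $\nu$-law of $(g,g',\boldsymbol\tau)$ with respect to $P'$ satisfies
\[
\mathcal K\le\theta^2s+2k\,E_\nu\KL(G_0^y\,|\,G)=o(s).
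\]
Under $P'$ the family $g'$ is independent of $V$, so $E_{P'}e^{\lambda V\cdot g'}\le e^{K\lambda^2/N}$ for all $\lambda$. The entropy inequality $\lambda E_\nu V\cdot g'\le\mathcal K+\log E_{P'}e^{\lambda V\cdot g'}$ then gives $|E_\nu V\cdot g'|\le K\sqrt{\mathcal K/N}$.

On the other hand, under $\nu$ and given $(g,v,\omega,\boldsymbol\tau)$, the density of $g'$ with respect to the Gaussian law is proportional to $p(v\,|\,tg+\sqrt{1-t^2}g')$. Integration by parts in $g'$ gives $E_\nu V\cdot g'=\sqrt{1-t^2}\,E_\nu V\cdot S$. Since $1-t^2\ge s/N$, we conclude that $|E_\nu V\cdot S|\le K\sqrt{\mathcal K/s}\to0$.
\end{proof}

We can now show that the $Y_i$ satisfy Stein's equation for the Gaussian law. At high temperature, Stein's method was applied to local fields in \cite{Cha10}. The identity \eqref{twopoint} below is a weak form of the TAP equation for correlations, for which see \cite{ABSY}.

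\begin{lemma}\label{stein}
Let $\varphi$ be smooth with compact support in $\R^3$, and let $\varphi'$ be its derivative in the last variable. Put $\varphi_i=\varphi(h_i,a,Y_i)$ and $\varphi_i'=\varphi'(h_i,a,Y_i)$. Then
\[
E_\nu\frac1N\sum_i\big(Y_i\varphi_i-\xi'(a)\varphi_i'\big)\to0 .
\]
\end{lemma}

\begin{proof}
We write $\approx$ when the difference of the two sides tends to $0$ in $L^1(\nu)$. For $w\in\ell^2$, let $D_w$ be the derivative in $g$ in the direction $w$, and put $f_w(x)=w\cdot e(x)$. For a fixed function $Q$ of $k$ replicas,
\begin{equation}\label{rule}
D_w\hE Q=\hE\,Q\Big(\sum_{l\le k}f_w(\tau^l)-kf_w(\tau^{k+1})\Big).
\end{equation}
In particular $D_wm_j=\hE f_w(\tau^1)(\tau_j^1-\tau_j^2)$, and for every number $b$,
\begin{equation}\label{rule2}
|D_wm_j|+|D_wa|+|D_w\kappa_N|\le K\hE|f_w(\tau^1)-b| .
\end{equation}
Denote by $D_i$, $D_{ij}$ and $D_{ijk}$ the derivatives in the directions $\partial_ie(m)$, $\partial_{ij}e(m)$ and $\partial_{ijk}e(m)$. The corresponding functions $f_w(x)$ are
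\[
\xi'((m,x))\,x_i,\qquad N^{-1}\xi''((m,x))\,x_ix_j,\qquad N^{-2}\xi'''((m,x))\,x_ix_jx_k .
\]
Differentiating $e(x)\cdot e(x')=N\xi((x,x'))$ also shows that, for $\|x\|\le1$, any vector $b$ and any matrix $A$,
\begin{equation}\label{norms}
\Big|\sum_ib_i\partial_ie(x)\Big|\le K|b|,\qquad\Big|\sum_{i,j}A_{ij}\partial_{ij}e(x)\Big|\le\frac{K|A|}{\sqrt N}.
\end{equation}
Let $J=\nabla^2H(m)$, so that $\|J\|_{\rm op}\le B$.

\smallskip
\emph{Step 1.} We first prove that, for every test function $\varphi$,
\begin{equation}\label{twopoint}
E_\nu\frac1N\sum_i\varphi_i\,(JC-\kappa_NC)_{ii}\to0 .
\end{equation}
Take $V=N^{-1}\sum_{i,j}\varphi_iC_{ij}\partial_{ij}e(m)$. Then $V\cdot g=N^{-1}\sum_i\varphi_i(JC)_{ii}$. By \eqref{norms} and \eqref{small}, $|V|\le K|\Gamma|/\sqrt N$, so the right side of \eqref{ibp} tends to $0$. We have $\dv V=I_1+I_2+I_3$, where
\[
I_1=\frac1N\sum_{i,j}C_{ij}D_{ij}\varphi_i,\qquad I_2=\frac1N\sum_{i,j,k}\varphi_iC_{ij}D_{ijk}m_k,\qquad I_3=\frac1N\sum_{i,j}\varphi_iD_{ij}C_{ij}.
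\]

Let $C_i$ be the $i$th row of $C$. The derivative $\sum_jC_{ij}D_{ij}$ corresponds to the function $f_i(x)=\xi''((m,x))x_i(C_i,x)$. On the cube, $|f_i|\le K\|C_i\|$ and $|\partial_if_i|\le K(\|C_i\|+1/N)$. Applied to $\partial_iH(m)$, this derivative gives $\partial_if_i(m)+\hE f_i(\tau^1)(J(\tau^1-\tau^2))_i$. By \eqref{rule2} and the Cauchy--Schwarz inequality,
\[
|I_1|\le\frac KN+\frac KN\sum_i\|C_i\|\Big(1+\hE\big|(J(\tau^1-\tau^2))_i\big|\Big)\le\frac KN+K(1+B)|\Gamma|\approx0 .
\]
Next,
\[
|I_2|=\Big|\hE\,\xi'''((m,\tau^1))(1-R_{12})\frac1{N^2}\sum_{i,j}\varphi_iC_{ij}\tau_i^1\tau_j^1\Big|\le K|\Gamma|\approx0 .
\]
For $I_3$, put $Q_{ll'}=N^{-1}\sum_i\varphi_i\tau_i^l\tau_i^{l'}$. We apply \eqref{rule}, and use \eqref{small} to replace each $\xi''((m,\tau^l))$ by $\xi''(a)$. This yields
\[
I_3\approx\xi''(a)\,\hE\big[Q_{11}(1-R_{12})+Q_{12}(R_{12}-1)-2Q_{13}(R_{13}-R_{23})\big].
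\]
By \eqref{pert2}, $2\hE Q_{13}R_{23}\approx\hE Q_{12}R_{12}+\hE Q_{12}\,\hE R_{12}$. The terms $\hE Q_{12}R_{12}$ cancel, and $Q_{11}$ does not depend on the replicas. Hence
\[
I_3\approx\xi''(a)\chi\,(Q_{11}-\hE Q_{12})=\frac{\kappa_N}N\sum_i\varphi_iC_{ii},
\]
which proves \eqref{twopoint}.

\smallskip
\emph{Step 2.} Now take $V=N^{-1}\sum_i\varphi_i\partial_ie(m)$, so that $V\cdot g=N^{-1}\sum_i\varphi_i\partial_iH(m)$. This field is a function $V(g,m,\chi)$. By \eqref{norms}, $|V|\le K/\sqrt N$ and
\[
\sqrt N\,|V(g,m,\chi)-V(g,\bar m,\bar\chi)|\le K(1+B)\big(\|m-\bar m\|+|\chi-\bar\chi|\big).
\]
Let $\bar m$ and $\bar\chi$ be the empirical means of $\tau^1$ and $1-R_{12}$ over the $k$ pairs of Lemma \ref{score}. Their mean square errors are at most $1/k$. That lemma applies to $V(g,\bar m,\bar\chi)$, so $\limsup|E_\nu V\cdot S|\le K/\sqrt k$ for every $k$. Thus the right side of \eqref{ibp} again tends to $0$.

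It remains to compute $\dv V=N^{-1}\sum_{i,j}\varphi_iD_{ij}m_j+N^{-1}\sum_iD_i\varphi_i$. By \eqref{small}, the first sum is
\[
\hE\,\xi''((m,\tau^1))(1-R_{12})\frac1N\sum_i\varphi_i\tau_i^1\approx\frac{\kappa_N}N\sum_i\varphi_im_i .
\]
In the second sum,
\[
D_i\varphi_i=\partial_a\varphi(h_i,a,Y_i)\,D_ia+\varphi_i'\Big(\xi'(a)+\frac{\xi''(a)m_i^2}N-m_iD_i\kappa_N+\sum_j(J-\kappa_N\mathrm{Id})_{ij}D_im_j\Big).
\]
For a vector $b$ with bounded entries, $N^{-1}\sum_ib_iD_i$ corresponds to the function $\xi'((m,x))(b,x)$, which concentrates under $\hE$ by \eqref{small}. So, by \eqref{rule2}, the terms with $D_ia$ and $D_i\kappa_N$ contribute $\approx0$. The last term contributes
\[
\hE\,\xi'((m,\tau^1))\frac1N\sum_i\varphi_i'\tau_i^1\big((J-\kappa_N\mathrm{Id})(\tau^1-\tau^2)\big)_i\approx\frac1N\sum_i\xi'(a)\varphi_i'\,(JC-\kappa_NC)_{ii},
\]
since the average over $i$ on the left is bounded by $K(1+B)$. The mean of the right side tends to $0$, by \eqref{twopoint} for the test function $\xi'(a)\varphi'$. Altogether,
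\[
E_\nu\frac1N\sum_i\varphi_i\partial_iH(m)=E_\nu\frac1N\sum_i\big(\kappa_N\varphi_im_i+\xi'(a)\varphi_i'\big)+o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
It remains to show that $a\to c$ in \eqref{goal}. Let $\Pi_N$ be the empirical law of the triples $(h_i,m_i,\partial_iH(m))$, and denote its coordinates by $(h,b,z)$. Since $\|\nabla H(m)\|\le B$, along a subsequence $(\Pi_N,a,\kappa_N)$ converges in law under $\nu$. Call the limit $(\Pi,a_*,\kappa_*)$. We apply Lemmas \ref{near} and \ref{single}(b) to a countable determining family of test functions. They show that, almost surely, the law of $(h,b)$ under $\Pi$ is the law of $(h,M_r)$ at $r=a_*$. In particular $|b|<1$ under $\Pi$, and
\begin{equation}\label{self}
EM_r^2=r\quad\text{at }r=a_* .
\end{equation}

Next we derive the critical point equation of $T$. Let $f$ be continuous with compact support in $\R\times(-1,1)\times\R$, and put $w_i=f(h_i,m_i,\partial_iH(m))$. For small $|\rho|$ the point $m+\rho w$ lies in the cube. Taylor's formula gives
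\[
T(m+\rho w)-T(m)\ge\rho\int f\cdot\big(z+h-x_a(b)\big)\,d\Pi_N-K|\rho|\,\Big|\int fb\,d\Pi_N\Big|-K_f(1+B)\rho^2 .
\]
The middle term accounts for the change in $\|m\|^2$, on which $\Theta$ depends in a Lipschitz way. Its constant $K$ does not depend on $f$. By Lemma \ref{near}, the left side is at most $o(1)$ in probability. Let $N\to\infty$, and then let $\rho\to0$ from both sides. Almost surely, first for a countable dense family of $f$ and then for all $f$,
\[
\Big|\int f\cdot\big(z+h-x_{a_*}(b)\big)\,d\Pi\Big|\le K\Big|\int fb\,d\Pi\Big| .
\]
The first linear functional of $f$ is therefore a multiple of the second. That is, $z+h-x_{a_*}(b)=\kappa'b$ holds $\Pi$-almost everywhere, for a random number $\kappa'$ with $|\kappa'|\le K$.

Put $\kappa=\kappa_*-\kappa'$, which is bounded. Given $(\Pi,a_*,\kappa_*)$, sample $(h,b,z)$ from $\Pi$ and let $Y=z-\kappa_*b$. We have shown that $(h,a_*,Y)$ has the law of
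\[
\big(h,\ a_*,\ X_{a_*}-h-\kappa M_{a_*}\big),
\]
where $(a_*,\kappa)$ is independent of $(h,Z)$. On the other hand, Lemma \ref{stein} gives
\[
E\big[Y\varphi(h,a_*,Y)-\xi'(a_*)\varphi'(h,a_*,Y)\big]=0
\]
for all test functions $\varphi$. So the conditional law of $Y$ given $(h,a_*)$ is $N(0,\xi'(a_*))$. By Lemma \ref{nongauss}, applied conditionally on $(h,a_*)$, this forces $a_*\le c$ almost surely.

For $r\le c$ the martingale property gives $EM_r^2=\psi_1(r)$. By \eqref{self}, $a_*$ is then a fixed point of $\psi_1$, and Proposition \ref{fixed} gives $a_*=c$. This proves \eqref{goal}, and with it the proposition.
\end{proof}

\section{Proof of Theorem \ref{lower}}\label{seclower}

We return to i.i.d.\ fields. Differentiability of the Parisi formula in the inverse temperature \cite{Tal06b,Pan08} implies that the mean of $\xi(R)$ under $EG_{N,1}$ tends to $\int\xi\,d\mu$. This limit exceeds $\xi(c)$, because $\mu$ is not a point mass. Choose $\eps\in(0,1-c)$ with $\xi(c+\eps)+\eps\xi(1)<\int\xi\,d\mu$, and let $A=\{|R|\ge c+\eps\}$. Since $\xi(R)\le\xi(|R|)$, we have $EG_{N,1}(A)\ge\eps$ for large $N$. Since $0\le u_t\le c$, the event $A$ implies $|R-u_t|\ge\eps$ for every $t$.

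Write $H^2=tH^1+\sqrt{1-t^2}H'$, where $H'$ is an independent copy of $H^1$, and let $E'$ denote expectation in $H'$. With $D=H^2-H^1$,
\[
\log\frac{G^2(\tau)}{G^1(\tau)}=D(\tau)-\log\sum_\sigma G^1(\sigma)e^{D(\sigma)} .
\]
Suppose that $\max_{\Sigma_N}|H^1|\le K_0N$. Then $E'D(\tau)\ge-K_0N(1-t)$, and $\log E'e^{D(\sigma)}\le(K_0+\xi(1))N(1-t)$ for all $\sigma$. Two applications of Jensen's inequality give
\[
E'G^2(\tau)\ge G^1(\tau)\exp\big(-(2K_0+\xi(1))N(1-t)\big)\qquad\text{for every }\tau .
\]
By \eqref{B}, the condition on $H^1$ fails with probability at most $\eps/2$ when $N$ is large. Therefore
\[
EG_{N,t}(A)\ge\frac\eps2\exp\big(-(2K_0+\xi(1))N(1-t)\big),
\]
which proves Theorem \ref{lower}. Corollary \ref{threshold} follows at once from the two theorems. \qed

\begin{thebibliography}{99}

\bibitem{ABSY} A. Adhikari, C. Brennecke, P. von Soosten and H.-T. Yau, Dynamical approach to the TAP equations for the Sherrington--Kirkpatrick model, \emph{J. Stat. Phys.} 183 (2021).

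\bibitem{AL26a} P. M. Aronow and P. Lopatto, Overlap structure of mixed even $p$-spin models, arXiv:2609.17442 (2026).

\bibitem{AL26b} P. M. Aronow and P. Lopatto, Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model, arXiv:2609.09103 (2026).

\bibitem{Asp08} T. Aspelmeier, Free-energy fluctuations and chaos in the Sherrington--Kirkpatrick model, \emph{Phys. Rev. Lett.} 100 (2008).

\bibitem{AC15a} A. Auffinger and W.-K. Chen, On properties of Parisi measures, \emph{Probab. Theory Related Fields} 161 (2015).

\bibitem{AC15b} A. Auffinger and W.-K. Chen, The Parisi formula has a unique minimizer, \emph{Comm. Math. Phys.} 335 (2015).

\bibitem{BSZ} G. Ben Arous, E. Subag and O. Zeitouni, Geometry and temperature chaos in mixed spherical spin glasses at low temperature: the perturbative regime, \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{Cha09} S. Chatterjee, Disorder chaos and multiple valleys in spin glasses, arXiv:0907.3381 (2009).

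\bibitem{Cha10} S. Chatterjee, Spin glasses and Stein's method, \emph{Probab. Theory Related Fields} 148 (2010).

\bibitem{Chen13} W.-K. Chen, Disorder chaos in the Sherrington--Kirkpatrick model with external field, \emph{Ann. Probab.} 41 (2013), 3345--3391.

\bibitem{Chen14} W.-K. Chen, Chaos in the mixed even-spin models, \emph{Comm. Math. Phys.} 328 (2014).

\bibitem{Chen17} W.-K. Chen, Variational representations for the Parisi functional and the two-dimensional Guerra--Talagrand bound, \emph{Ann. Probab.} 45 (2017).

\bibitem{CHL18} W.-K. Chen, M. Handschy and G. Lerman, On the energy landscape of the mixed even $p$-spin model, \emph{Probab. Theory Related Fields} 171 (2018).

\bibitem{CP13} W.-K. Chen and D. Panchenko, An approach to chaos in some mixed $p$-spin models, \emph{Probab. Theory Related Fields} 157 (2013).

\bibitem{CPS} W.-K. Chen, D. Panchenko and E. Subag, The generalized TAP free energy, \emph{Comm. Pure Appl. Math.} 76 (2023). Numbering as in arXiv:1812.05066.

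\bibitem{Eld20} R. Eldan, A simple approach to chaos for $p$-spin models, \emph{J. Stat. Phys.} 181 (2020).

\bibitem{EldTame} R. Eldan, Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation, \emph{Probab. Theory Related Fields} 176 (2020).

\bibitem{GG} S. Ghirlanda and F. Guerra, General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity, \emph{J. Phys. A} 31 (1998).

\bibitem{G03} F. Guerra, Broken replica symmetry bounds in the mean field spin glass model, \emph{Comm. Math. Phys.} 233 (2003).

\bibitem{OAI26} OpenAI, The low-temperature Sherrington--Kirkpatrick free-energy limiting law, preprint (2026), github.com/openai/math.

\bibitem{Pan08} D. Panchenko, On differentiability of the Parisi formula, \emph{Electron. Commun. Probab.} 13 (2008).

\bibitem{PanBook} D. Panchenko, \emph{The Sherrington--Kirkpatrick Model}, Springer, 2013.

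\bibitem{Pan14} D. Panchenko, The Parisi formula for mixed $p$-spin models, \emph{Ann. Probab.} 42 (2014).

\bibitem{Pan18a} D. Panchenko, Free energy in the Potts spin glass, \emph{Ann. Probab.} 46 (2018). Numbering as in arXiv:1512.00370.

\bibitem{Pan18b} D. Panchenko, Free energy in the mixed $p$-spin models with vector spins, \emph{Ann. Probab.} 46 (2018). Numbering as in arXiv:1512.04441.

\bibitem{Sub} E. Subag, Free energy landscapes in spherical spin glasses, \emph{Duke Math. J.} 173 (2024).

\bibitem{Tal06} M. Talagrand, The Parisi formula, \emph{Ann. of Math.} 163 (2006).

\bibitem{Tal06b} M. Talagrand, Parisi measures, \emph{J. Funct. Anal.} 231 (2006).

\end{thebibliography}

\end{document}
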